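\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{St}[Th]{Proposition}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Co}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\ldH}{\underline{\dim}_{\mathrm{H}}}
\newcommand{\scalprod}[2]{\langle{#1},{#2}\rangle}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
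\newcommand{\cK}{\mathcal{K}}
\newcommand{\fS}{\mathfrak{S}}
\DeclareMathOperator{\BV}{BV}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title{Sharp dimension estimates for vectorial measures\\ with analytically restricted spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest lower Hausdorff dimension of a measure subject to a homogeneous constant coefficient PDE, or to a real analytic Fourier constraint, is shown to be the smallest dimension of a flat solution. We also obtain absolute continuity and rectifiability in the critical dimension. This proves a conjecture of Arroyo-Rabasa, De Philippis, Hirsch, and Rindler. For constraints that are merely smooth, we give a counterexample.
\end{abstract}

\section{Introduction}\label{S1}
We follow the terminology of~\cite{Stolyarov}: measures are non-negative, and a charge is a $\Co^l$-valued Borel measure of finite variation on~$\R^d$. The Fourier transform has the kernel~$e^{-2\pi i\scalprod{\xi}{x}}$, and~$\spec\mu$ is the support of~$\hat\mu$. We write~$B_r(x)$ for the closed ball and~$B_r$ for~$B_r(0)$. The symbol~$\lesssim$ hides a multiplicative constant, and~$\asymp$ means that~$\lesssim$ holds in both directions.

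Given a map~$\Omega$ from~$S^{d-1}$ to a Grassmannian of complex subspaces of~$\Co^l$, let~$\BV^\Omega$ be the space of charges~$\mu$ with~$\hat\mu(\xi)\in\Omega(\xi/|\xi|)$ for all~$\xi\ne0$. Put~$\Omega^{-1}(a)=\{\zeta\in S^{d-1}\mid a\in\Omega(\zeta)\}$. Roginskaya and Wojciechowski~\cite{RW} asked how small the quantity
\[
\ldH\mu=\inf\{\dim_{\mathrm H}F\mid F\text{ is a Borel set},\ \mu(F)\ne0\}
\]
can be for a non-zero~$\mu\in\BV^\Omega$. The obvious competitors are modelled on~$a\otimes\Ha^k|_\pi$, where~$\pi$ is a $k$-dimensional plane. The Fourier transform of this flat object lives on~$\pi^\perp$, which leads to the number
\begin{equation}\label{kOmega}
k(\Omega)=d-\max\{\dim W\mid W\cap S^{d-1}\subset\Omega^{-1}(a)\text{ for some }a\ne0\}.
\end{equation}
Here and below~$W$ is a linear subspace of~$\R^d$.

We say that~$\mu$ has property~$(R_k)$ if the restriction of~$|\mu|$ to the set
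\[
\big\{x\ \big|\ \limsup_{r\to0}r^{-k}|\mu|(B_r(x))>0\big\}
\]
is $k$-rectifiable, that is, absolutely continuous with respect to~$\Ha^k$ and carried by countably many Lipschitz images of~$\R^k$. The remaining part of~$|\mu|$ always vanishes on sets of finite~$\Ha^k$ measure (see Theorem~6.9 in~\cite{Mattila}). Thus~$(R_k)$ implies~$|\mu|\ll\Ha^k$ and~$\ldH\mu\ge k$. Our main result is as follows.

\begin{Th}\label{Main}
Let~$\Omega$ be real analytic and let~$k=k(\Omega)$. Every~$\mu\in\BV^\Omega$ has property~$(R_k)$. If~$\BV^\Omega\neq\{0\}$, then the minimum of~$\ldH\mu$ over~$\BV^\Omega\setminus\{0\}$ equals~$k$.
\end{Th}

For differential constraints, no constant rank assumption is needed.

\begin{Th}\label{PDE}
Let~$\mathcal A=\sum_{|\alpha|\le s}A_\alpha\partial^\alpha$ have constant matrix coefficients. Define~$k$ by~\eqref{kOmega} with~$\Omega(\zeta)=\ker\sum_{|\alpha|=s}A_\alpha\zeta^\alpha$. Then every $\Co^l$-valued Radon measure~$\mu$ solving~$\mathcal A\mu=0$ in an open set has property~$(R_k)$. In particular,~$|\mu|\ll\Ha^k$.
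\end{Th}

Theorem~\ref{PDE} proves Conjecture~1.6 of Arroyo-Rabasa, De Philippis, Hirsch, and Rindler~\cite{APHF}, together with the stronger form~$|\mu|\ll\Ha^k$ stated after it. As noted there, Rai\c{t}\u{a} raised the same question. Ayoush and Wojciechowski conjectured the bound~$\ldH\mu\ge k(\Omega)$ for all smooth line bundles (Conjecture~1.5 in~\cite{AW}). Theorem~\ref{Main} confirms it for analytic bundles. In the smooth category it is false.

\begin{Th}\label{Counter}
For any~$d\ge3$ and~$\eps>0$, there exist a~$C^\infty$ line bundle~$\Omega$ with~$k(\Omega)=d-1$ and a non-zero~$\mu\in\BV^\Omega$ with~$\ldH\mu\le1+\eps$.
\end{Th}

The closest earlier results rest on a spectral gap. For smooth~$\Omega$, Stolyarov~\cite{Stolyarov} proved that~$\ldH\mu\ge k'$ if each set~$\Omega^{-1}(a)\cap(-\Omega^{-1}(a))$,~$a\ne0$, misses some $k'$-dimensional subspace. In particular,~$\ldH\mu\ge1$ whenever~$k(\Omega)\ge1$, so the number~$1$ in Theorem~\ref{Counter} is optimal. For differential constraints, property~$(R_{k'})$ was obtained under the same condition in~\cite{APHF}, extending the theorem of De Philippis and Rindler~\cite{DR}. One always has~$k'\le k(\Omega)$, with equality for first order systems and for scalar second order equations. In general the two numbers are far apart. The symbol of~$\partial_1^3+\dots+\partial_d^3$ has zeros on every two-dimensional plane, so~$k'=1$, whereas Theorem~\ref{PDE} gives the sharp value~$\lceil d/2\rceil$. Ayoush~\cite{Ayoush} improved the gap bound for some operators. The bound~$k(\Omega)$ was known for the rectifiable part of~$\mu$, see~\cite{APHF,AW}.

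As in~\cite{DR} and~\cite{Stolyarov}, we use that on small scales~$\mu$ resembles a fixed vector times a measure with spectrum in a cone. By an \emph{analytic cone} we mean a set~$V=-V$ that consists of the origin and the common zeros of a family of positively homogeneous real analytic functions~$\R^d\setminus\{0\}\to\R$. Fix~$k\in[1..d]$ and call such a cone \emph{admissible} if it contains no subspace of dimension~$d-k+1$. The first step is an $L_2$ estimate.

\begin{Th}\label{Energy}
Let~$V$ be admissible and let~$\eps>0$. If~$\nu$ is a finite measure with~$\spec\nu\subset V+B_1$, then
\[
\int_{B_R}|\hat\nu(\xi)|^2\,d\xi\lesssim R^{d-k+\eps}\|\nu\|^2,\qquad R\ge1.
\]
\end{Th}

The proof combines the multilinear restriction theorem of Bennett, Carbery, and Tao~\cite{BCT} with a broad--narrow dichotomy in the spirit of Bourgain and Guth~\cite{BG}, and proceeds by induction on the cone. Multilinear Kakeya inequalities were used earlier to estimate the dimension of measures with Alberti representations~\cite{BKO}.

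The second step removes the~$\eps$. The $k$-dimensional density of a measure can grow, on average, only at scales where the measure is not invariant along a $k$-plane. We show that such scales cost less than what is gained from the lack of flatness. The outcome is a pointwise statement.

\begin{Th}\label{General}
Let~$\A$ be a real analytic matrix function on~$\R^d\setminus\{0\}$, positively homogeneous of degree zero. Let~$\A'$ be a smooth matrix function with~$|\partial^\alpha\A'(\xi)|\lesssim|\xi|^{-1-|\alpha|}$ for all~$\alpha$ and~$|\xi|\ge1$. Suppose that two charges~$\mu$ and~$\sigma$ (possibly with different numbers of components) satisfy
\begin{equation}\label{Constraint}
\A(\xi)\hat\mu(\xi)=\A'(\xi)\hat\sigma(\xi),\qquad|\xi|\ge1.
\end{equation}
Put~$V_a=\{0\}\cup\{\xi\ne0\mid\A(\xi)a=\A(-\xi)a=0\}$. Let~$G$ be the set of points~$x$ such that~$V_a$ is admissible for~$a=\frac{d\mu}{d|\mu|}(x)$. Then the restriction of~$\mu$ to~$G$ has property~$(R_k)$.
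\end{Th}

\begin{proof}[Derivation of Theorems~\ref{Main} and~\ref{PDE} from Theorem~\ref{General}]
Property~$(R_0)$ is trivial, so let~$k\ge1$. For Theorem~\ref{Main}, take~$\sigma=0$ and let~$\A(\xi)$ be the orthogonal projection onto~$\Omega(\xi/|\xi|)^\perp$. For Theorem~\ref{PDE}, multiply~$\mu$ by a smooth cutoff. The principal part of~$\mathcal A$ maps the product to a sum of derivatives of charges of order less than~$s$. Taking the Fourier transform and dividing by~$|\xi|^s$ gives~\eqref{Constraint}. In both cases~$V_a$ is admissible for all~$a\ne0$.

It remains to check sharpness in Theorem~\ref{Main} when~$k<d$. Let~$a$ and~$W$ realize the maximum in~\eqref{kOmega}, and let~$\xi'$ be the projection of~$\xi$ onto~$W^\perp$. Take a non-zero Schwartz function~$\psi$ on~$W^\perp$ with compact spectrum, and a Schwartz function~$\varphi$ with~$\hat\varphi=1$ near the origin. Set
\[
\hat\mu(\xi)=(1-\hat\varphi(\xi))\,\hat\psi(\xi')\,(a-\A(\xi)a).
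\]
Since~$\A(\xi)a$ vanishes on~$W$, the smooth piece of~$\hat\psi(\xi')\A(\xi)a$ localized to~$|\xi|\asymp2^j$ is the Fourier transform of a function of $L_1$ norm~$O(2^{-j})$. So~$\mu\in\BV^\Omega$ differs from~$a\otimes\psi\Ha^k|_{W^\perp}$ by a summable function.
\end{proof}

\begin{Rem}
In the range~$k'$, the paper~\cite{APHF} also gives absolute continuity with respect to the integral-geometric measure. We do not prove this refinement for~$k$. For~$\Omega$ that is smooth but not analytic, our positive results do not replace the theorem of~\cite{Stolyarov}.
\end{Rem}

Theorem~\ref{Energy} is proved in Section~\ref{S2}. Section~\ref{S3} contains the multiscale estimates for measures, and Section~\ref{S4} deduces Theorem~\ref{General} from them. Section~\ref{S5} is devoted to Theorem~\ref{Counter}.

\section{Multilinear restriction considerations}\label{S2}
Put~$m=d-k$ and~$w_s(y)=(1+|y|^2)^{-s/2}$. Fix a smooth radial function~$\zeta$ with~$1_{B_2}\le\zeta\le1_{B_3}$. For an analytic cone~$V$, let~$I(V)$ be the set of all positively homogeneous real analytic functions vanishing on~$V\setminus\{0\}$, and let
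\[
V_W=\{0\}\cup\{\xi\in V\setminus\{0\}\mid\nabla P(\xi)\perp W\text{ for all }P\in I(V)\}.
\]
This is again an analytic cone, and the set of pairs~$(W,\xi)$ with~$\xi\in V_W$ is closed. By Frisch's theorem~\cite{Frisch}, the ring of real analytic functions on~$S^{d-1}$ is Noetherian. Hence there are no infinite strictly decreasing sequences of analytic cones. When proving a statement about~$V$, we may therefore assume it for all smaller cones.

\begin{Le}\label{Cones}
Let~$V$ be admissible.
\begin{enumerate}[1\textup{)}]
\item If~$\dim W=m$ and~$\xi\notin W$, then~$\xi+W\not\subset V$.
\item If~$\dim W=m+1$ and~$V\ne\{0\}$, or if~$\dim W=m$ and~$V\not\subset W$, then~$V_W\ne V$.
\end{enumerate}
\end{Le}
\begin{proof}
A closed symmetric cone containing~$\xi+W$ contains~$\R\xi+W$. This proves the first claim. If~$V_W=V$, then~$I(V)$ is stable under differentiation along~$W$. By analyticity and symmetry,~$\xi+W\subset V$ for every~$\xi\in V\setminus\{0\}$. In both cases this contradicts admissibility.
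\end{proof}

We call Schwartz functions~$\varphi_1,\dots,\varphi_q$ a \emph{transversal $q$-tuple} for~$V$ if there are closed balls~$U_i\not\ni0$ and functions~$P_i\in I(V)$ with the following properties. The spectrum of~$\varphi_i$ lies in the interior of~$U_i$. The vectors~$\nabla P_1(\xi_1),\dots,\nabla P_q(\xi_q)$ are linearly independent for all~$\xi_i\in U_i$. Finally,
\begin{equation}\label{Transversal}
\dim W=d-q+1\ \Longrightarrow\ \min_{U_i}|\partial_eP_i|\gtrsim1\text{ for some }i\text{ and some unit }e\in W.
\end{equation}
If the gradients are independent at the centers of the balls, the last two properties hold for all sufficiently small radii.

\begin{Le}\label{Dichotomy}
Let~$\nu$ be a tempered measure with spectrum in~$V$. Either~$\spec\nu\subset V_W$ for some~$W$ of dimension~$d-q+1$, or there is a transversal $q$-tuple with~$\varphi_i*\nu(0)\ne0$ for all~$i$.
\end{Le}
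\begin{proof}
Consider the span of the vectors~$\nabla P(\xi)$, where~$P\in I(V)$ and~$\xi\in\spec\nu\setminus\{0\}$. If its dimension is less than~$q$, choose~$W$ orthogonal to it. Otherwise pick~$q$ independent vectors~$\nabla P_i(\xi_i)$, and test~$\hat\nu$ against functions supported near the~$\xi_i$.
\end{proof}

Write~$\nu^{x,r}(F)=\nu(x+rF)$ and~$S(\nu,r)=\iint(1-|x-y|/r)_+\,d\nu(x)\,d\nu(y)$. This quantity is comparable to~$\sum\nu(Q)^2$, summed over a grid of cubes of side~$r$. By Young's inequality,
\begin{equation}\label{Young}
r^{-d}\int|\varphi*\nu^{x,r}(0)|^2\,dx\lesssim S(\nu,r)\qquad\text{if }|\varphi|\lesssim w_{d+1}.
\end{equation}

We need the multilinear restriction theorem (Theorem~1.16 and Section~5 in~\cite{BCT}; see also Theorems~1.1 and~1.2 in~\cite{Bejenaru}). Let~$2\le q\le d$, and let~$E_1,\dots,E_q$ be the Fourier extension operators of compact smooth hypersurfaces whose normals are linearly independent at all $q$-tuples of points. Then
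\[
\Big\|\prod E_ig_i\Big\|_{L_{2/(q-1)}(B_R)}\lesssim R^\eps\prod\|g_i\|_{L_2}.
\]
We use its standard thickened form: if~$\spec f_i$ lies within~$O(r)$ of the $i$-th hypersurface, then
\begin{equation}\label{BCT}
\Big\|\prod f_i\Big\|_{L_{2/(q-1)}(\R^d)}\lesssim r^{q/2-\eps}\prod\|f_i\|_{L_2}.
\end{equation}
To pass to this form on a ball of radius~$1/r$, foliate each neighborhood by translates of the hypersurface and expand the exponential in a Taylor series in the translation parameter. Then sum over the balls, using cutoffs with spectrum in~$B_r$. For~$q=1$, the bound~\eqref{BCT} follows from the Cauchy--Schwarz inequality.

\begin{Le}\label{Multilinear}
Fix a transversal $q$-tuple for~$V$. If~$\nu$ is a finite measure with spectrum in~$V+B_1$ and~$r$ is small, then
\[
r^{-d}\int\min_i|\varphi_i*\nu^{x,r}(0)|^2\,dx\lesssim r^{-\eps}\|\nu\|^{\frac2{q+1}}\big(rS(\nu,r)\big)^{\frac q{q+1}}.
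\]
\end{Le}
\begin{proof}
Let~$f_i=\varphi_i*\nu^{0,r}$ and~$F=\min_i|f_i|$. The left-hand side equals~$\|F\|_{L_2}^2$. The spectrum of~$f_i$ lies within~$O(r)$ of~$\{P_i=0\}\cap U_i$. So~\eqref{Young} and~\eqref{BCT} give
\[
\|F\|_{L_{2q/(q-1)}}\lesssim r^{1/2-\eps}S(\nu,r)^{1/2}.
\]
Also~$\|F\|_{L_1}\lesssim\|\nu\|$. Now apply H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Energy}]
Let~$\Sigma_V(r)$ be the supremum of~$S(\nu,r)$ over measures with~$\|\nu\|\le1$ and spectrum in~$V+B_1$. By~\eqref{Young} and Plancherel's theorem, it suffices to prove
\begin{equation}\label{EnergyS}
\Sigma_V(r)\lesssim r^{k-\eps},\qquad r\le1,
\end{equation}
for all~$\eps>0$. If~$V=\{0\}$, our measures have bounded density and~\eqref{EnergyS} is clear. So let~$V\ne\{0\}$. By Lemma~\ref{Cones}, we may assume~\eqref{EnergyS} for every~$V_W$ with~$\dim W=m+1$.

The set~$\mathfrak P$ of measures with~$\int w_{d+1}\,d\nu\le1$ is weak-* compact, and its sequences that converge weak-* also converge as tempered distributions. Let~$\Sigma_V^\circ(r)$ be the supremum of~$S(\zeta\nu,r)$ over~$\nu\in\mathfrak P$ with spectrum in~$V+B_{1/2}$. Majorizing~$\zeta$ by a Schwartz function with spectrum in~$B_{1/2}$ shows that~$\Sigma_V^\circ\lesssim\Sigma_V$. Put~$a(x,\rho)=\int w_{d+1}\,d\nu^{x,\rho}$. For~$r\le1$,
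\begin{equation}\label{Localize}
S(\nu,r\rho)\lesssim\rho^{-d}\int S(\zeta\nu^{x,\rho},r)\,dx,\qquad\rho^{-d}\int a(x,\rho)^2\,dx\lesssim S(\nu,\rho).
\end{equation}
Let~$C_0=C_0(d)$ be the product of these two constants. Then
\begin{equation}\label{Submult}
\Sigma_V(r\rho)\le C_0\Sigma_V^\circ(r)\Sigma_V(\rho),\qquad\rho\le\tfrac12,
\end{equation}
and the same holds for every cone in place of~$V$.

We first make the induction hypothesis uniform in~$W$. For each~$W$ there is~$r_W\le\frac12$ with~$C_0\Sigma^\circ_{V_W}(r_W)<r_W^{k-\eps}$. For fixed~$r$, the function~$W\mapsto\Sigma^\circ_{V_W}(r)$ is upper semicontinuous, so this inequality persists for nearby subspaces. Iterating~\eqref{Submult} and using compactness of the Grassmannian, we get~\eqref{EnergyS} for all~$V_W$ with one constant. Hence there is~$r_1<1$ such that the open set
\[
\mathcal O=\big\{\nu\in\mathfrak P\ \big|\ C_0S(\zeta\nu,r_1)<\tfrac12r_1^{k-2\eps}\big\}
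\]
contains every~$\nu\in\mathfrak P$ whose spectrum lies in some~$V_W$.

Apply Lemma~\ref{Dichotomy} with~$q=k$. By compactness, there are finitely many transversal $k$-tuples and numbers~$\eta,\rho_0>0$ with the following property: each~$\nu\in\mathfrak P\setminus\mathcal O$ with spectrum in~$V+B_{\rho_0}$ satisfies~$\min_i|\varphi_i*\nu(0)|>\eta$ for one of the tuples.

Now let~$\|\nu\|\le1$,~$\spec\nu\subset V+B_1$, and let~$\rho\le\rho_0$ be small. Split the first integral in~\eqref{Localize} according to whether~$\nu^{x,\rho}/a(x,\rho)$ belongs to~$\mathcal O$. If it does not, then
\[
S(\zeta\nu^{x,\rho},r_1)\lesssim a(x,\rho)^2\lesssim\min_i|\varphi_i*\nu^{x,\rho}(0)|^2
\]
for one of the tuples. Lemma~\ref{Multilinear} therefore yields
\[
\Sigma_V(r_1\rho)\le\tfrac12r_1^{k-2\eps}\Sigma_V(\rho)+C\rho^{-\frac\eps{k+1}}\big(\rho\Sigma_V(\rho)\big)^{\frac k{k+1}}.
\]
The function~$y(\rho)=\rho^{2\eps-k}\Sigma_V(\rho)$ thus satisfies~$y(r_1\rho)\le\frac12y(\rho)+C'y(\rho)^{k/(k+1)}$, and so it is bounded. Since~$\eps$ is arbitrary,~\eqref{EnergyS} follows.
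\end{proof}

\section{Multiscale considerations}\label{S3}
Put~$n=k+1$ and~$\nu_{x,r}=r^{-k}\nu^{x,r}$. Let~$\cT$ be the set of smooth functions~$f$ with~$|\partial^\alpha f|\le w_{n+|\alpha|}$ for~$|\alpha|\le d+5$. For a non-zero measure~$\nu$ with~$\int w_n\,d\nu<\infty$ and a subspace~$\pi$, define the following functions of~$(x,r)$:
\begin{gather*}
\sM=\int w_n\,d\nu_{x,r},\qquad\Theta=\int w_{n+2}\,d\nu_{x,r},\qquad\sB_\pi=\int\dist(y,\pi)^2w_{n+4}(y)\,d\nu_{x,r}(y),\\
\sN_\pi=\sup\Big\{\Big|\int\partial_ef\,d\nu_{x,r}\Big|\ \Big|\ f\in\cT,\ e\in\pi,\ |e|\le1\Big\}.
\end{gather*}
Thus~$\sM$ and~$\Theta$ are smoothed densities,~$\sB_\pi$ measures the distance from a plane, and~$\sN_\pi$ measures the lack of invariance along it. Taking minima over $k$-dimensional~$\pi$, set
\begin{gather*}
\sN=\min_\pi\sN_\pi,\qquad\sL=\frac{\sN^2}{\sM},\qquad\sD'=\min_\pi\Big(\sB_\pi+\frac{\sN_\pi^2}{\sM}\Big),\\
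\sZ=\frac{(\sM-n\Theta)_+^2}{\sM},\qquad\sD=\sD'+\sZ.
\end{gather*}
We think of~$\sL$ as loss and of~$\sD$ as dissipation. Clearly,~$\sL\le\sD\lesssim\sM$. The quantities~$\sM$ and~$\sN_\pi$ change by bounded factors when~$x$ moves by~$O(r)$. For~$r\le1$,
\begin{equation}\label{Scaling}
r\sM(x,1)\le\sM(x,r)\lesssim r^{-k}\nu(B_1(x))+r\sM(x,1).
\end{equation}

For the sake of compactness, we allow~$\nu$ to carry an extra mass~$c\ge0$ at infinity. This mass adds~$cr$ to~$\sM(x,r)$ and affects neither~$\Theta$,~$\sB_\pi$,~$\sN_\pi$, nor the spectrum. The corresponding mass of~$\nu_{x,r}$ is~$cr$. A \emph{state} is such an object with~$\sM(0,1)=1$, and~$\nu_{x,r}/\sM(x,r)$ is the state of~$\nu$ at~$(x,r)$. We identify a state with the probability measure~$w_n\nu+c\delta_\infty$ on the one-point compactification of~$\R^d$. The space~$\fS$ of states is then compact, and the set~$\fS(V)$ of states with spectrum in~$V$ is closed. All the functions above are jointly continuous in the state,~$x$,~$r$, and~$\pi$. For~$\sN_\pi$ this holds because the functions~$\partial_ef/w_n$ form a pre-compact subset of~$C_0(\R^d)$.

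If a state has~$\sD(0,1)=0$, then it is carried by a $k$-plane~$\pi$, is invariant along~$\pi$, and satisfies~$\Theta(0,1)\ge1/n$. So on~$\R^d$ it equals~$\theta\Ha^k|_\pi$ with~$\theta\gtrsim1$. Call~$(x,r)$ \emph{flat} if~$\sD(x,r)\le\delta_0\sM(x,r)$. By compactness, we may fix~$\delta_0>0$ so small that at flat points
\begin{equation}\label{Flat}
\nu(B_r(x))\gtrsim r^k\sM(x,r),\qquad\sN_{\pi'}(x,r)\gtrsim\sM(x,r)\quad\text{whenever }\dim\pi'=k+1.
\end{equation}

We begin with a monotonicity inequality that involves no spectral assumptions. A dot denotes the derivative~$-r\partial_r$.

\begin{St}\label{Monotone}
There is~$\eps_0>0$ such that~$\sU=\Theta+\eps_0\sZ$ is comparable to~$\sM$ and has the following property. Let~$\nu$ be a finite measure, and let~$0<\chi\le1$ be smooth with~$|\partial^\alpha\chi|\le r^{-|\alpha|}\chi$ for~$|\alpha|\le d+5$. Then, at scale~$r$,
\[
\int\dot\sU\chi\,d\nu\le\int\big(-c\sD+C\sL+Cr^2|\nabla\log\chi|^2\sM\big)\chi\,d\nu.
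\]
The positive constants~$\eps_0$,~$c$, and~$C$ depend on~$d$ only.
\end{St}
\begin{proof}
If~$n\Theta\le\sM/2$, then~$\sZ\ge\sM/4$. Hence~$\sU\asymp\sM$. Assume~$r=1$. Let~$\Delta_\pi$ be the Laplacian along a $k$-plane~$\pi$ and let~$\Pi$ be the projection onto~$\pi$. Direct differentiation gives
\begin{equation}\label{Derivatives}
\dot\sM=n\Theta-\sM,\qquad\dot\Theta=-\tfrac1n\Delta_\pi\sM-(n+2)\sB_\pi.
\end{equation}
Every derivative of~$w_n$ is a multiple of an element of~$\cT$. This and the Cauchy--Schwarz inequality give
\begin{equation}\label{Gradient}
|\partial^\alpha\Pi\nabla\sM|\lesssim\sN_\pi,\qquad|\nabla\sM-\Pi\nabla\sM|\lesssim(\sB_\pi\sM)^{1/2}.
\end{equation}
The function~$Y=\sM-n\Theta$ satisfies~$Y\le\sM$,~$\dot\sM=-Y$, and~$\dot Y=-Y-n\dot\Theta$. Therefore,
\begin{equation}\label{Zdot}
\dot\sZ\le-\sZ+C\frac{Y_+}{\sM}\min_\pi(\sB_\pi+\sN_\pi)\le-\tfrac12\sZ+C\sD'.
\end{equation}

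Take a smooth partition of unity~$\{\eta_j\}_{j\in\Z^d}$ consisting of translates of one non-negative function, with~$\eta_j$ supported in~$B_d(j)$. Let~$\pi_j$ minimize~$\sN_\pi(j,1)$, and let~$\Pi_j$ be the projection onto~$\pi_j$. On~$B_{d+1}(j)$ we have~$\sN_{\pi_j}\asymp\sN$, and hence~$\sB_{\pi_j}\ge\sD'-C\sL$. On the support of~$\eta_j$, use~\eqref{Derivatives} with~$\pi=\pi_j$, and write
\begin{equation}\label{Three}
\chi\eta_j\Delta_{\pi_j}\sM=\Div(\chi\eta_j\Pi_j\nabla\sM)-\eta_j\scalprod{\nabla\chi}{\Pi_j\nabla\sM}-\chi\scalprod{\nabla\eta_j}{\Pi_j\nabla\sM}.
\end{equation}
Note that~$\sN\lesssim(\sL\sD)^{1/2}$ at points that are not flat.

The vector field in the first term of~\eqref{Three} is parallel to~$\pi_j$. By~\eqref{Gradient}, its components belong to~$C\chi(j)\sN(j,1)\cT$ after a translation by~$j$. So the integral of this term with respect to~$\nu$ is~$O(\chi(j)\sN(j,1)^2)$. If~$B_d(j)$ contains a flat point, then~\eqref{Flat} bounds this by~$C\int_{B_{d+1}(j)}\sL\chi\,d\nu$. If not, we use that the term is pointwise~$O(\chi\sN)$. In both cases its integral is~$O(\int_{B_{d+1}(j)}(\sL\sD)^{1/2}\chi\,d\nu)$.

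The second term is at most~$C\eta_j\chi(\sL+|\nabla\log\chi|^2\sM)$ in absolute value.

Since~$\sum_j\nabla\eta_j=0$, the sum of the third terms at~$x$ is bounded by~$C\chi\max|(\Pi_j-\Pi_i)\nabla\sM|$, where~$i$ and~$j$ range over~$B_d(x)$. If~$x$ is not flat, this is~$O(\chi\sN)$. Let~$x$ be flat. Take a unit vector~$e\in\pi_j$, and suppose that~$v=e-\Pi_ie\ne0$. Then~$|v|\sN_{\R v}\le\sN_{\pi_j}+\sN_{\pi_i}\lesssim\sN$. Applying~\eqref{Flat} to~$\pi_i\oplus\R v$, we obtain~$\sM\lesssim\sN/|v|$. Thus~$\|\Pi_j-\Pi_i\|\lesssim\sN/\sM$. Also~$|\nabla\sM|\lesssim(\sD\sM)^{1/2}$ by~\eqref{Gradient}. So the sum of the third terms is always~$O(\chi(\sL\sD)^{1/2})$.

Altogether,
\[
\int\dot\Theta\chi\,d\nu\le\int\big(-\sD'+C(\sL\sD)^{1/2}+C|\nabla\log\chi|^2\sM\big)\chi\,d\nu.
\]
Add a small multiple of~\eqref{Zdot}, and use that~$2(\sL\sD)^{1/2}\le t\sD+\sL/t$ for small~$t>0$.
\end{proof}

The rest of the section shows that a spectral restriction makes~$\sL$ small in comparison with~$\sD$. Fix an admissible cone~$V_0$. By Lemma~\ref{Cones} and compactness, there is a closed symmetric cone~$\cK$ with~$\cK\cap V_0=\{0\}$ whose interior meets every plane~$\xi+W$, where~$\dim W=m$,~$\xi\perp W$, and~$\xi\ne0$. Put
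\begin{multline*}
\sE=\sup\Big\{\Big|\int h\,d\nu\Big|\ \Big|\ h\text{ is Schwartz},\ \spec h\subset\cK\cap\{|\xi|\ge1\},\\
|\partial^\alpha\hat h(\xi)|\le|\xi|^{-d-3}\text{ for }|\alpha|\le n+4\Big\}.
\end{multline*}
This number vanishes if~$\spec\nu\subset V_0$, and changes by a bounded factor under bounded translations of~$\nu$. The next lemma is an excess decay estimate, modelled on Allard's regularity theory~\cite{Allard}.

\begin{Le}\label{Decay}
Let~$\nu$ be a state for which~$\delta^2=\sD(0,1)$ is sufficiently small. Then, for~$|x|\le7$ and~$r\le1$,
\[
\sL(x,r)\lesssim r\delta^2+C_r(\delta^4+\sE^2).
\]
\end{Le}
\begin{proof}
Choose~$\pi$ with~$\sB_\pi(0,1)\le\delta^2$ and~$\sN_\pi(0,1)\le\delta$, and write~$y=(y',y'')\in\pi\times\pi^\perp$. Let~$\theta_0$ and~$\theta_1$ be the projections onto~$\pi$ of~$\zeta(y'')\nu$ and of~$\zeta(y'')y''\nu$. Let~$\varphi$ be a radial Schwartz function on~$\pi$ with~$\hat\varphi=1$ on the unit ball, and put~$\bar\theta_i=\varphi*\theta_i$. On the ball~$|y'|\le10$ we have
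\begin{equation}\label{Low}
\bar\theta_0\gtrsim1,\qquad|\nabla\bar\theta_0|+|\nabla\bar\theta_1|+|\nabla^2\bar\theta_1|\lesssim\delta.
\end{equation}
The first bound follows by compactness, and the second from~$\sN_\pi\le\delta$. We claim that for smooth~$g$ supported in this ball,
\begin{equation}\label{High}
|\scalprod{\theta_i-\bar\theta_i}{g}|\lesssim\|g\|_{C^{d+3}}(\delta^2+\sE),\qquad i=0,1.
\end{equation}

Take a smooth function~$H$ on~$\R^d\setminus\{0\}$, homogeneous of degree~$-m$ and supported in~$\cK\cap\{|\xi''|\lesssim|\xi'|\}$, such that
\[
\int H(\xi',\xi'')\,d\xi''=1,\qquad\int\xi''H(\xi',\xi'')\,d\xi''=0\qquad\text{for }\xi'\ne0.
\]
To construct it, prescribe these moments on a small ball in~$\cK\cap(\xi'+\pi^\perp)$, and glue by a partition of unity on the unit sphere of~$\pi$. The bounds are uniform in~$\pi$ by compactness. Define~$h$ by~$\hat h(\xi)=H(\xi)(1-\hat\varphi(\xi'))\hat g(\xi')$. Then~$|\int h\,d\nu|\lesssim\|g\|_{C^{d+3}}\sE$. On~$\pi$, the function~$h$ equals~$g-\varphi*g$ and its normal derivatives vanish. Hence
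\[
|h(y)-\zeta(y'')(g-\varphi*g)(y')|\lesssim\|g\|_{C^{d+3}}|y''|^2w_{n+4}(y).
\]
Integration against~$\nu$ gives~\eqref{High} for~$i=0$. For a component of~$\theta_1$, argue in the same way with~$H$ of degree~$-m-1$ that has zero integral in~$\xi''$ and prescribed first moments.

Now let~$f_0\in\cT$ and~$f(y)=r^{1-k}f_0((y-x)/r)$, so that~$\int\partial_ef_0\,d\nu_{x,r}=\int\partial_ef\,d\nu$. Split~$f=f_1+f_2$, where~$f_1=\zeta(\cdot-x)f$. Then~$f_2\in Cr^2\cT$. The traces~$g_0(y')=f_1(y',0)$ and~$g_1(y')=\nabla_{y''}f_1(y',0)$ satisfy
\begin{equation}\label{Traces}
\int|g_0|\lesssim r,\qquad\int|y'-x'|\,|g_1(y')|\,dy'\lesssim r.
\end{equation}
Let~$e\in\pi$ and~$b\in\pi^\perp$, with~$|e|\le1$ and~$|b|\lesssim\delta$. Expand~$\partial_ef_1$ in~$y''$ to first order, and~$\partial_bf_1$ to order zero. Since~$\sB_\pi\le\delta^2$, the remainders contribute at most~$C_r\delta^2$. Using~\eqref{High}, and then~\eqref{Low} and~\eqref{Traces}, we obtain
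\begin{align*}
\int\partial_{e+b}f_1\,d\nu
&=\int\big(-g_0\,\partial_e\bar\theta_0+\scalprod{g_1}{\bar\theta_0b-\partial_e\bar\theta_1}\big)\,dy'+O\big(C_r(\delta^2+\sE)\big)\\
&=\Big\langle\int g_1,\ \bar\theta_0(x')b-\partial_e\bar\theta_1(x')\Big\rangle+O\big(r\delta+C_r(\delta^2+\sE)\big).
\end{align*}
The main term vanishes for~$b=b(e)=\partial_e\bar\theta_1(x')/\bar\theta_0(x')$. This vector is linear in~$e$, has size~$O(\delta)$, and does not depend on~$f_0$. Moreover,~$|\int\partial_{e+b}f_2\,d\nu|\lesssim r^2\delta$. The plane~$\{e+b(e)\mid e\in\pi\}$ therefore shows that
\[
\sN(x,r)\lesssim r\delta+C_r(\delta^2+\sE).
\]
It remains to use that~$\sM(x,r)\gtrsim r$, by~\eqref{Scaling}.
\end{proof}

For a state~$\nu$, put
\[
\cL_j=\int_{|x|\le1}\sL(x,2^{-j})\,d\nu(x),\qquad\cD_j=\int_{|x|<6}\sD(x,2^{-j})\,d\nu(x).
\]
For every state and every small~$r$, at least one of the following holds.
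\begin{enumerate}[(a)]
\item $\sM(y,r)\lesssim r\sD(y,1)$ for all~$y\in B_3$.
\item $r^n\le\nu(B_4)\lesssim\cD_0$.
\item $\nu(B_5)\ge c_1$ for a fixed~$c_1>0$, and~$\sD(x_1,1)\lesssim\cD_0$ for some~$x_1$ with~$|x_1|<6$.
\end{enumerate}
Indeed, if~$\nu(B_4)\le r^n$, then by~\eqref{Flat} no point~$(y,1)$ with~$y\in B_3$ is flat, and~\eqref{Scaling} gives~(a). Otherwise, either no~$(y,1)$ with~$y\in B_4$ is flat, which gives~(b), or~\eqref{Flat} and averaging give~(c).

Let~$\cE=\sE^2$ if~$\nu(B_5)\ge c_1$, and let~$\cE=0$ otherwise. For each large~$j$ there is~$\delta_j>0$ such that
\begin{equation}\label{SmallD}
\cD_0\le\delta_j\quad\Longrightarrow\quad\cL_j\lesssim2^{-j}\cD_0+C_j\cE.
\end{equation}
To see this, take~$r=2^{-j}$. In case~(a) we use~$\sL\lesssim\sM$. Case~(b) is excluded if~$\delta_j$ is small. In case~(c) we apply Lemma~\ref{Decay} to the state at~$(x_1,1)$.

The next lemma is where Theorem~\ref{Energy} is used. The factor~$\cD_0$ in it is essential.

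\begin{Le}\label{Broad}
Let~$V$ be admissible. Fix~$\eta>0$ and a transversal $(k+1)$-tuple for~$V$. For~$\nu\in\fS(V)$, let~$X_r$ be the set of~$x\in B_2$ such that~$\min_i|\varphi_i*\nu_{x,r}(0)|\ge\eta\sM(x,r)$. Then, with~$\gamma=1/(6k+12)$,
\[
r^{-d}\int_{X_r}\nu(B_r(x))\sM(x,r)\,dx\lesssim r^\gamma\cD_0
\]
for all small~$r$, uniformly in~$\nu$.
\end{Le}
\begin{proof}
Denote the left-hand side by~$Q$. In case~(a), we have~$Q\lesssim\int_{B_3}\sM(y,r)\,d\nu(y)\lesssim r\cD_0$. So assume that~(b) or~(c) holds. Then~$\nu(B_5)\geq c_1$ or~$\nu(B_4)\ge r^n$, and the proof of the alternative allows us to assume~$\nu(B_4)\ge r^n$ in both cases.

Let~$\psi\ge0$ be a Schwartz function with~$\psi\ge\frac12$ on~$B_2$ and~$\|\nabla\psi\|_{L_\infty}\lesssim r^{-1/2}$. The difference between~$\varphi_i*(\psi\nu)_{x,r}(0)$ and~$\psi(x)\varphi_i*\nu_{x,r}(0)$ is~$O(r^{1/2}\sM(x,r))$. Since~$\nu(B_r(x))\lesssim r^k\sM(x,r)$, it follows that
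\begin{equation}\label{Qbound}
Q\lesssim r^{-d-k}\int\min_i|\varphi_i*(\psi\nu)^{x,r}(0)|^2\,dx.
\end{equation}

First take~$\psi=1_{B_3}*\rho^{-d}\phi(\cdot/\rho)$. Here~$\phi\ge0$ is a Schwartz function with unit integral and spectrum in~$B_1$, and~$\rho$ is a small positive power of~$r$. Then~$\|\psi\nu\|\lesssim\nu(B_4)+r^n\lesssim\nu(B_4)$. The measure~$(\psi\nu)^{0,\rho}$ has spectrum in~$V+B_1$. Apply Lemma~\ref{Multilinear} and~\eqref{EnergyS} to it at scale~$r/\rho$. Since~$(k+1)^2/(k+2)=k+1/(k+2)$, we get
\begin{equation}\label{FirstQ}
Q\lesssim r^{-k}(r/\rho)^{k+\frac1{k+2}-\eps}\nu(B_4)^2\lesssim r^{3\gamma}\nu(B_4)^2,
\end{equation}
provided that~$\eps$ and the power defining~$\rho$ are small. As~$\nu(B_4)\lesssim1$, this settles case~(b).

In case~(c), take a fixed~$\psi$ with spectrum in~$B_1$. Choose~$\pi$ with~$\sB_\pi(x_1,1)\lesssim\cD_0$, and choose~$i$ and~$e\perp\pi$ as in~\eqref{Transversal}. The smooth function
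\[
F(\xi)=e^{2\pi i\scalprod{x_1}{\xi}}\,\widehat{\psi\nu}(\xi)
\]
is supported in~$V+B_1$. On~$r^{-1}U_i$, it therefore vanishes unless~$|P_i(r\xi)|\lesssim r$. Consider a line parallel to~$e$ that meets~$r^{-1}\spec\varphi_i$. Its intersection with~$r^{-1}U_i$ has length at least~$c/r$, and on this intersection~$F$ vanishes outside an interval of length~$O(1)$. By Plancherel's theorem and the Poincar\'e inequality on these lines,~\eqref{Qbound} implies
\[
Q\lesssim r^m\int_{r^{-1}\spec\varphi_i}|F|^2\lesssim r^m\int_{r^{-1}U_i}|\partial_e^2F|^2.
\]
Up to a constant and a modulation,~$\partial_e^2F$ is the Fourier transform of~$\scalprod{y-x_1}{e}^2\psi\nu$. This is a \emph{non-negative} measure with spectrum in~$V+B_1$, and its mass is~$O(\cD_0)$. Theorem~\ref{Energy} gives~$Q\lesssim r^{-\gamma}\cD_0^2$. Take the geometric mean of this bound and~\eqref{FirstQ}.
\end{proof}

\begin{St}\label{Absorb}
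Let~$V\subset V_0$ be an analytic cone and let~$\eps>0$. For all sufficiently large~$K$, every~$\nu\in\fS(V)$ satisfies
\begin{equation}\label{H}
\sum_{j=K}^J\cL_j\le\eps\sum_{j=0}^J\cD_j,\qquad J\ge K.
\end{equation}
\end{St}

We prepare the proof with two lemmas.

\begin{Le}\label{Stable}
Let~$K$ be large in terms of~$\eps$. If~\eqref{H} holds on a closed set of states, then on a neighborhood of that set
\begin{equation}\label{Block}
\sum_{j=K}^J\cL_j\le2\eps\sum_{j=0}^J\cD_j+C_K\cE,\qquad K\le J\le2K.
\end{equation}
\end{Le}
\begin{proof}
By~\eqref{SmallD}, the inequality holds for all states with~$\cD_0\le\delta=\min_{K\le j\le2K}\delta_j$. Suppose that states with~$\cD_0>\delta$ violate~\eqref{Block} for some fixed~$J$ and converge to a point of our set. Passing to a subsequence, assume that their sums~$\sum_{j\le J}\cD_j$ converge to some~$D\in[\delta,\infty)$. The functionals~$\cL_j$ are upper semicontinuous and the~$\cD_j$ are lower semicontinuous. So~\eqref{H} for the limit state gives~$2\eps D\le\eps D$, a contradiction.
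\end{proof}

Multiplying~\eqref{Block} for the state at~$(x,\rho)$ by~$\rho^k\sM(x,\rho)^2$, we see that it compares the sums
\[
\sum_{j=K}^J\int_{B_\rho(x)}\sL(y,2^{-j}\rho)\,d\nu(y)\qquad\text{and}\qquad\sum_{j=0}^J\int_{|y-x|<6\rho}\sD(y,2^{-j}\rho)\,d\nu(y).
\]
For any~$\nu$ and~$J\le2K$, the first sum obeys the trivial bound
\begin{equation}\label{Trivial}
\sum_{j=K}^J\int_{B_\rho(x)}\sL(y,2^{-j}\rho)\,d\nu(y)\le C_K\,\nu(B_\rho(x))\sM(x,\rho).
\end{equation}

\begin{Le}\label{Glue}
Let~$\nu\in\fS(V_0)$ and~$i_0\ge1$. For~$i\ge i_0$, suppose that the state of~$\nu$ at~$(x,2^{-i})$ satisfies~\eqref{Block} for all~$x\in B_2$ outside a set~$X^i$. Then, with~$C=C(d)$,
\[
\sum_{j=i_0+K}^J\cL_j\le C\eps\sum_{j=0}^J\cD_j+C_K\sum_{i\ge i_0}2^{id}\int_{X^i}\nu(B_{2^{-i}}(x))\sM(x,2^{-i})\,dx.
\]
\end{Le}
\begin{proof}
Here~$\cE=0$ for all the states involved. Let~$\rho=2^{-i}$. Use the rescaled inequality~\eqref{Block} for~$x\notin X^i$ and~\eqref{Trivial} for~$x\in X^i$, in both cases with upper index~$\min(2K,J-i)$. Integrate over~$x\in B_2$ against~$\rho^{-d}\,dx$, and sum over~$i=i_0,i_0+K,\dots$ with~$i+K\le J$. Each scale occurs at most three times on the right.
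\end{proof}

\begin{proof}[Proof of Proposition~\ref{Absorb}]
Suppose first that~$V\subset W$, where~$\dim W=m$. For~$g\in C_0^\infty(W)$, the projection of~$g(y'')\nu$ onto~$W^\perp$ has spectrum in~$\{0\}$, so it is a polynomial. It is summable with the weight~$w_{k+1}$, so it is constant. Thus~$\nu$ is invariant along~$W^\perp$, and~$\sL=0$.

Otherwise, by Lemma~\ref{Cones}, we may assume the proposition for all~$V_W$ with~$\dim W=m$. Fix such a~$W$. Lemma~\ref{Stable} gives~\eqref{Block}, with some~$K_W$, on a neighborhood of~$\fS(V_W)$. This neighborhood contains~$\fS(V_{W'})$ for all~$W'$ close to~$W$. Lemma~\ref{Glue} with empty exceptional sets then gives~\eqref{H} on these~$\fS(V_{W'})$, with~$C\eps$ and~$K_W+1$. Increasing~$K$ only weakens~\eqref{H}. So, by compactness of the Grassmannian,~\eqref{H} holds with~$C\eps$ and a single~$K$ on the closed set~$\bigcup_W\fS(V_W)$. By Lemma~\ref{Stable},~\eqref{Block} holds with~$C\eps$ on an open neighborhood~$\mathcal O$ of this set.

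By Lemma~\ref{Dichotomy} with~$q=k+1$, the compact set~$\fS(V)\setminus\mathcal O$ is covered by finitely many sets of the form~$\{\min_i|\varphi_i*\nu(0)|>\eta\}$. Let~$\nu\in\fS(V)$ and apply Lemma~\ref{Glue}, taking for~$X^i$ the union of the corresponding sets~$X_{2^{-i}}$. By Lemma~\ref{Broad}, the error term is~$O(2^{-\gamma i_0}\cD_0)$ uniformly in~$\nu$. For large~$i_0$ it is at most~$\eps\cD_0$. This proves~\eqref{H} with~$i_0+K$ in place of~$K$ and with~$C(d)\eps$ in place of~$\eps$.
\end{proof}

\section{Passage from measures to charges}\label{S4}
Let~$\mu$ and~$\sigma$ be as in Theorem~\ref{General}. Put~$\nu=|\mu|+|\sigma|$, and write~$\mu=p\nu$ and~$\sigma=p'\nu$. Fix a vector~$a_0$ for which~$V_0=V_{a_0}$ is admissible. We measure the oscillation of~$p$ by
\begin{align*}
T(x,r)&=\frac1{\sM(x,r)}\min_{a\in\Co^l}\ \sup_{|g|+|\nabla g|\le w_{n+1}}\Big|\int\big(p(x+ry)-a\big)g(y)\,d\nu_{x,r}(y)\Big|,\\
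T_0(x,r)&=\frac1{\sM(x,r)}\int|p(x+ry)-a_0|\,w_{n+1}(y)\,d\nu_{x,r}(y).
\end{align*}
Then~$T\le T_0$. Both functions change by a factor of at most~$e^{C|x-x'|/r}$ when~$x$ is replaced by~$x'$. Also~$T(x,r)\le C_tT(x,tr)$ for~$t\ge1$, and likewise for~$T_0$, with~$C_t$ locally bounded. The proof of the next lemma uses the random grids of Nazarov, Treil, and Volberg~\cite{NTV}.

\begin{Le}\label{Square}
For $\nu$-almost every~$x$,
\[
\int_0^1T(x,r)^2\,\frac{dr}r<\infty,\qquad\limsup_{r\to0}T_0(x,r)\le|p(x)-a_0|.
\]
\end{Le}
\begin{proof}
The second claim follows from the Besicovitch differentiation theorem, because~$w_{n+1}/w_n$ tends to zero at infinity.

Let~$\mathcal M$ be the centered maximal operator of~$\nu$. It is bounded on~$L_2(\nu)$, and it dominates averages with the weights~$w_n((\cdot-x)/r)$. Translate the dyadic grid by a uniformly distributed vector in~$[0,1)^d$. Let~$p=\sum_{j\ge0}d_j$ be the corresponding martingale expansion in~$L_2(\nu)$, where~$d_0+\dots+d_j$ is the conditional expectation on cubes of side~$2^{-j}$.

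Fix~$x$ and~$r=2^{-i}$, and test~$T(x,r)$ with~$a=\sum_{j\le i}d_j(x)$. For~$j>i$, the function~$d_j$ has mean zero on cubes of side~$2^{1-j}$. It therefore contributes~$O(2^{i-j}\mathcal Md_j(x))$. With probability at least~$\frac12$, for all~$j\le i$ the point~$x$ is at distance at least~$c2^{(i-j)/2}r$ from the boundary of its cube of side~$2^{-j}$. On this event,~$d_j-d_j(x)$ vanishes on a ball of that radius about~$x$. It therefore contributes~$O(2^{(j-i)/2}\mathcal Md_j(x))$ for almost every~$x$. Hence
\[
T(x,2^{-i})^2\lesssim\mathbb E\Big(\sum_{j\ge0}2^{-|i-j|/2}\mathcal Md_j(x)\Big)^2.
\]
Summing over~$i\ge0$ and integrating gives the bound~$C\,\mathbb E\sum_j\|d_j\|^2_{L_2(\nu)}\lesssim\|\nu\|$.
\end{proof}

\begin{Le}\label{BlockCharge}
For every~$\eps>0$ there are~$K$ and~$\delta\in(0,1)$ with the following property. If~$T_0(x,r)+r\le\delta$, then the state~$\nu'$ of~$\nu$ at~$(x,r)$ satisfies~\eqref{Block}, and~$\cE\lesssim(T(x,r)+r)^2\nu'(B_5)$.
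\end{Le}
\begin{proof}
We keep the letters~$p$ and~$p'$ for the rescaled densities. For any vector~$a$ and~$|\xi|\ge r$, equation~\eqref{Constraint} reads
\[
\A(\xi)a\,\widehat{\nu'}(\xi)=\A(\xi)\,[(a-p)\nu']^\wedge(\xi)+\A'(\xi/r)\,[p'\nu']^\wedge(\xi).
\]
Let~$h$ be a fixed Schwartz function with compact spectrum disjoint from~$V_0$, or any of the functions in the definition of~$\sE$. Let~$r$ be small and let~$a$ be close to~$a_0$. On~$\spec h$, at least one of~$\A(\xi)a$ and~$\A(-\xi)a$ stays away from zero. We split~$\hat h$ by a homogeneous partition of unity and replace some pieces of~$h$ by their complex conjugates, which is harmless as~$\nu'$ is real. We may thus assume that~$|\A(\xi)a|\gtrsim1$ on the support of~$\hat h(-\xi)$. Multiply the equation by~$\hat h(-\xi)(\A(\xi)a)^*/|\A(\xi)a|^2$ and integrate. The result is
\begin{equation}\label{Testing}
\begin{gathered}
\int h\,d\nu'=\int g_1(a-p)\,d\nu'+\int g_2p'\,d\nu',\\
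|g_1|+|\nabla g_1|\lesssim w_{n+1},\qquad|g_2|\lesssim rw_{n+1}.
\end{gathered}
\end{equation}

Taking~$a=a_0$ shows that every limit of states~$\nu'$ with~$T_0+r\to0$ belongs to~$\fS(V_0)$. So~\eqref{Block} follows from Proposition~\ref{Absorb} and Lemma~\ref{Stable} if~$\delta$ is small.

To bound~$\cE$, we may assume~$\nu'(B_5)\ge c_1$. Let~$a$ be a minimizer in the definition of~$T$. Testing with a multiple of~$w_{n+1}$ gives~$|a-a_0|\lesssim T_0\le\delta$. So~\eqref{Testing} applies to this~$a$ and yields~$\sE\lesssim T+r$.
\end{proof}

We will also use the following theorem of Edelen, Naber, and Valtorta~\cite{ENV} (Theorem~B in~\cite{Tolsa}). A finite measure~$\lambda$ is $k$-rectifiable, and in particular~$\lambda\ll\Ha^k$, if at $\lambda$-almost every~$x$ its upper $k$-density is positive, its lower $k$-density is finite, and
\begin{equation}\label{Jones}
\int_0^1\inf_P\int_{B_r(x)}\frac{\dist(y,P)^2}{r^{k+2}}\,d\lambda(y)\,\frac{dr}r<\infty.
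\end{equation}
The infimum is taken over affine $k$-planes.

\begin{proof}[Proof of Theorem~\ref{General}]
We construct a weight that decays wherever~$p$ oscillates, and insert it into Proposition~\ref{Monotone}. The parameters are chosen in the following order: a small~$\eps$; then~$K$ and~$\delta$ from Lemma~\ref{BlockCharge}; a large~$\Lambda$; a number~$\tau>0$ for which~$\Lambda\tau4^K$ is small; and a large~$A$.

Let~$\phi\ge0$ be a smooth function with unit integral supported in~$B_1$, and let~$\phi_\rho=\rho^{-d}\phi(\cdot/\rho)$. For~$\rho>0$ and~$0<r\le1$, put
\begin{gather*}
f(x,\rho)=\min\Big\{1,\ A\,T(x,\rho/\tau)+A\rho+\big(A\,T_0(x,\rho/\tau)-1\big)_+\Big\},\\
g(\cdot,\rho)=f(\cdot,\rho)^2*\phi_\rho,\qquad\kappa(x,r)=r\int_r^\infty g(x,\rho)\,\frac{d\rho}{\rho^2},\\
\chi(x,r)=\exp\Big(-\Lambda\int_r^1\kappa(x,\rho)\,\frac{d\rho}\rho\Big).
\end{gather*}
Then~$0\le\kappa\le1$ and~$\dot\chi=-\Lambda\kappa\chi$. The Lipschitz constant of~$f(\cdot,\rho)$ is~$O(\tau/\rho)$, independently of~$A$. Hence~$\rho|\nabla g|\lesssim\tau g^{1/2}$, and~$\rho^{|\alpha|}|\partial^\alpha g|\lesssim\tau$ for~$\alpha\ne0$. Since
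\[
\log\chi(x,r)=-\Lambda\int_r^\infty g(x,\rho)\big(\min(\rho,1)-r\big)\,\frac{d\rho}{\rho^2},
\]
the Cauchy--Schwarz inequality gives
\begin{equation}\label{Chi}
r|\nabla\log\chi|\lesssim\Lambda\tau\kappa^{1/2},\qquad r^{|\alpha|}|\partial^\alpha\log\chi|\lesssim\Lambda\tau\quad(\alpha\ne0).
\end{equation}

We claim that for all~$x$, all~$\rho\le1$, and all~$J\in[K..2K]$,
\begin{multline}\label{Local}
\sum_{j=K}^J\int_{B_\rho(x)}\sL(y,2^{-j}\rho)\,d\nu(y)\le2\eps\sum_{j=0}^J\int_{B_{6\rho}(x)}\sD(y,2^{-j}\rho)\,d\nu(y)\\
+C_K\int_{B_{6\rho}(x)}(\kappa\sM)(y,\rho)\,d\nu(y),
\end{multline}
where~$C_K$ does not depend on~$\Lambda$,~$\tau$, or~$A$. Indeed, if~$A$ is large in terms of~$\tau$ and~$\delta$, then the following holds on~$B_{7\rho}(x)\times[\rho,2\rho]$. If~$T_0(x,\rho)+\rho\le\delta$, then~$f\ge T(x,\rho)+\rho$; otherwise~$f=1$. In the first case~$\kappa(y,\rho)\ge\frac12(T(x,\rho)+\rho)^2$ on~$B_{6\rho}(x)$, and we use Lemma~\ref{BlockCharge}. In the second case~$\kappa(y,\rho)\ge\frac12$ there, and we use~\eqref{Trivial}.

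The sequence~$\chi(x,2^{-j}\rho)$ does not increase in~$j$, and~\eqref{Local} holds for each~$J\in[K..2K]$. By summation by parts, we may insert these weights into both sums, and the weight~$\chi(x,\rho)$ into the last term. By~\eqref{Chi} and the choice of~$\tau$, we may then replace~$\chi(x,\cdot)$ by~$\chi(y,\cdot)$ at the cost of a factor of~$2$ on each side. Now integrate over~$x\in\R^d$ against~$\rho^{-d}\,dx$. Sum over~$\rho=2^{-t-iK}$,~$i=0,1,\dots$, truncating the last blocks as in Lemma~\ref{Glue}, and integrate over~$t\in[0,1]$. The scales above~$2^{-K}$ are estimated trivially. For every natural~$J$ we obtain
\begin{equation}\label{Global}
\int_{2^{-J}}^1\!\int\sL\chi\,d\nu\,\frac{dr}r\le C_K\|\nu\|^2+\int_{2^{-J}}^1\!\int\big(C\eps\sD+C_K\kappa\sM\big)\chi\,d\nu\,\frac{dr}r,
\end{equation}
where~$C=C(d)$.

Let~$E(r)=\int\sU\chi\,d\nu$. Proposition~\ref{Monotone},~\eqref{Chi}, and the relation~$\sU\asymp\sM$ give
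\[
\dot E\le\int\big(-c\sD+C\sL+(C\Lambda^2\tau^2-c\Lambda)\kappa\sM\big)\chi\,d\nu.
\]
Integrate over the scales and use~\eqref{Global}. If~$\eps$ is small in terms of~$d$ and~$\Lambda$ is large in terms of~$K$, all the error terms are absorbed. Therefore,
\begin{equation}\label{Final}
\sup_J\int(\sM\chi)(x,2^{-J})\,d\nu(x)+\int_0^1\!\int\sD\chi\,d\nu\,\frac{dr}r<\infty.
\end{equation}

Let~$x$ be a point where Lemma~\ref{Square} holds and~$|p(x)-a_0|<c/A$, with~$c$ small. For small~$\rho$, the term containing~$T_0$ in the definition of~$f$ vanishes on~$B_\rho(x)$. So~$g(x,\rho)\lesssim A^2(T(x,\rho/\tau)^2+\rho^2)$, and hence~$\inf_r\chi(x,r)>0$. By~\eqref{Final} and Fatou's lemma, for $\nu$-almost every such~$x$,
\begin{equation}\label{Pointwise}
\liminf_{r\to0}\sM(x,r)<\infty,\qquad\int_0^1\sD(x,r)\,\frac{dr}r<\infty.
\end{equation}
Countably many of the balls~$\{|a-a_0|<c/A\}$, where~$A$ depends on~$a_0$, cover the set of all~$a$ with admissible~$V_a$. Moreover,~$p$ is a positive multiple of~$d\mu/d|\mu|$ almost everywhere with respect to~$|\mu|$. So~\eqref{Pointwise} holds $|\mu|$-almost everywhere on~$G$.

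Finally, let~$\lambda$ be the restriction of~$|\mu|$ to the points of~$G$ at which~$|\mu|$ has positive upper $k$-density. By the differentiation theorem,~$\lambda$ also has positive upper density almost everywhere. Since~$\lambda\le\nu$,~\eqref{Pointwise} shows that its lower density is finite and that~\eqref{Jones} holds. Hence~$\lambda$ is $k$-rectifiable.
\end{proof}

\section{Riesz product considerations}\label{S5}
We may assume~$0<\eps<1/d$. Fix integers~$t\ge4(2d+1)/\eps$ and~$s\ge4(t+d)(d-1)/\eps$. For a large integer~$L$, define the real number~$N$ by~$L^s=N^{d-1-\eps}$. Then~$L^{t+d}\le N^{\eps/4}$. The constants below may depend on~$s$ and~$t$, but not on~$L$.

Given~$u_1,\dots,u_s\in B_1$, put~$v_z=\sum z_iu_i$ for non-zero~$z\in\Z^s\cap[-L,L]^s$. Let~$\varrho=3sL/N$ and~$\lambda_0=N^{-1+1/d}$, so that~$\varrho=o(\lambda_0)$ as~$L\to\infty$.

\begin{Le}\label{Random}
For large~$L$, the~$u_i$ can be chosen so that~$|v_z|\ge\lambda_0$ for all~$z$, and so that the set~$E\subset S^{d-1}$ of directions of the points of~$\bigcup_zB_\varrho(v_z)$ contains no great circle.
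\end{Le}
\begin{proof}
Choose the~$u_i$ independently and uniformly in~$B_1$. If~$z^1,\dots,z^j$ are linearly independent and~$j\le t$, then~$v_{z^1},\dots,v_{z^j}$ have a bounded joint density. This is because the matrix with rows~$z^1,\dots,z^j$ has a~$j\times j$ minor of absolute value at least one. In particular, the first requirement fails with probability~$O(L^s\lambda_0^d)=O(N^{-\eps})$.

Fix a two-dimensional subspace~$P$ and a dyadic number~$\lambda\in[\lambda_0,2sL]$. Let~$X$ be the number of~$z$ with~$|v_z|\le\lambda$ and~$\dist(v_z,P)\le2\varrho$. Put~$X_0=\lambda N^{1-\eps/2}$, so that~$X_0\ge N^{1/(2d)}\ge2(2L+1)^t$. A subspace of dimension less than~$t$ contains at most~$(2L+1)^t$ of our vectors~$z$. So, if~$X\ge X_0$, the counted vectors form at least~$(X_0/2)^t$ linearly independent ordered $t$-tuples. The expected number of such tuples is~$O((L^s\lambda^2\varrho^{d-2})^t)$. By Markov's inequality,
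\[
\mathbb P(X\ge X_0)\lesssim\big(L^{d-1}N^{-\eps/2}\big)^t\le N^{-2d-1}.
\]
Thus, with probability tending to one,~$X<X_0$ for all~$\lambda$ and all~$P$ in a $1/N$-net of~$O(N^{2d})$ planes.

Now let~$P$ be arbitrary. If~$B_\varrho(v_z)$ meets~$P$, then~$v_z$ lies within~$2\varrho$ of the nearest plane of the net. The directions of this ball cover a part of~$P\cap S^{d-1}$ of length~$O(\varrho/|v_z|)$. The total covered length is therefore~$O(\varrho N^{1-\eps/2}\log N)=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Counter}]
Write~$\|\theta\|$ for the distance from~$\theta$ to~$\Z$. Let~$F$ be a $1$-periodic trigonometric polynomial of degree less than~$L$ and of mean one, with
\[
F(\theta)\asymp L(1+L\|\theta\|)^{-4}.
\]
One may take the convolution of the right-hand side with a Jackson kernel, suitably normalized. Let~$\psi$ be a strictly positive Schwartz function with unit integral and spectrum in~$B_{sL/N}$. With the~$u_i$ from Lemma~\ref{Random}, put
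\[
\Phi_J(x)=\prod_{j=0}^{J-1}\prod_{i=1}^sF\big(N^j\scalprod{u_i}{x}\big).
\]

Expand this product, or any product of the same form whose factors have degree at most~$L$, and multiply it by~$\psi$. Each term other than the product of the means has spectrum in a ball~$N^jB_\varrho(v_z)$, where~$j$ is the largest index involved. None of these balls contains the origin. Hence the~$\psi\Phi_J$ are probability densities, and their Fourier transforms stabilize on bounded sets. They converge weakly to a probability measure~$\nu$ whose spectrum lies in the union of~$B_{sL/N}$ and the cone over~$E$. The same expansion shows that
\[
\int\sin^2\big(\pi N^j\scalprod{u_i}{x}\big)\,d\nu(x)=\int_0^1\sin^2(\pi\theta)F(\theta)\,d\theta\lesssim L^{-2}.
\]

By Fatou's lemma, for suitable~$C$ and~$R$, the set~$A$ of points that belong to infinitely many of the sets
\[
A_J=\Big\{x\in B_R\ \Big|\ \sum_{j<J}\sum_{i\le s}\big\|N^j\scalprod{u_i}{x}\big\|^2\le CJL^{-2}\Big\}
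\]
has positive $\nu$-measure. Here~$C$ does not depend on~$L$. Since~$N\ge L$, the defining inequality of~$A_J$ persists on its $N^{-J}$-neighborhood, with a larger~$C$. Also,
\[
\log F(\theta)\ge\log L-C-CL^2\|\theta\|^2.
\]
So~$\Phi_J\ge(cL^s)^J$ on that neighborhood. As~$\int\psi\Phi_J=1$, the set~$A_J$ can be covered by~$C_{L,R}(N^{1+\eps}/c)^J$ balls of radius~$N^{-J}$. Thus~$\dim_{\mathrm H}A\le1+2\eps$ if~$L$ is large.

The set~$E$ is closed, symmetric, and non-empty. Take a smooth function~$u\ge0$ on~$S^{d-1}$ whose zero set is exactly~$E$, and let
\[
\Omega(\omega)=\Co\cdot(1,u(\omega)\omega)\subset\Co^{d+1},\qquad\omega\in S^{d-1}.
\]
We have~$\Omega(\omega)=\Omega(-\omega)$ if and only if~$\omega\in E$. Since~$E$ contains no great circle,~$k(\Omega)=d-1$. Let~$a=(1,0,\dots,0)$, and let~$\varphi$ be a real Schwartz function with~$\hat\varphi=1$ on~$B_{sL/N}$. Then~$\mu=a\otimes(\nu-\varphi*\nu)$ belongs to~$\BV^\Omega$, and~$\mu(A)=\nu(A)a\ne0$. Hence~$\ldH\mu\le1+2\eps$, and~$\eps$ was arbitrary.
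\end{proof}

\begin{thebibliography}{99}
\bibitem{Allard} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.

\bibitem{APHF} A.~Arroyo-Rabasa, G.~De Philippis, J.~Hirsch, and F.~Rindler, \emph{Dimensional estimates and rectifiability for measures satisfying linear PDE constraints}, Geom. Funct. Anal. \textbf{29} (2019), 639--658; arXiv:1811.01847.

\bibitem{Ayoush} R.~Ayoush, \emph{On finite configurations in the spectra of singular measures}, arXiv:2108.12036.

\bibitem{AW} R.~Ayoush and M.~Wojciechowski, \emph{On dimension and regularity of bundle measures}, arXiv:1708.01458.

\bibitem{BKO} D.~Bate, I.~Kangasniemi, and T.~Orponen, \emph{Cheeger's differentiation theorem via the multilinear Kakeya inequality}, arXiv:1904.00808.

\bibitem{Bejenaru} I.~Bejenaru, \emph{The multilinear restriction estimate: a short proof and a refinement}, Math. Res. Lett. \textbf{24} (2017); arXiv:1601.03336.

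\bibitem{BCT} J.~Bennett, A.~Carbery, and T.~Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. \textbf{196} (2006), 261--302.

\bibitem{BG} J.~Bourgain and L.~Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{DR} G.~De Philippis and F.~Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. \textbf{184} (2016), 1017--1039.

\bibitem{ENV} N.~Edelen, A.~Naber, and D.~Valtorta, \emph{Quantitative Reifenberg theorem for measures}, arXiv:1612.08052.

\bibitem{Frisch} J.~Frisch, \emph{Points de platitude d'un morphisme d'espaces analytiques complexes}, Invent. Math. \textbf{4} (1967), 118--138.

\bibitem{Mattila} P.~Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{NTV} F.~Nazarov, S.~Treil, and A.~Volberg, \emph{The $Tb$-theorem on non-homogeneous spaces}, Acta Math. \textbf{190} (2003), 151--239.

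\bibitem{RW} M.~Roginskaya and M.~Wojciechowski, \emph{Singularity of vector valued measures in terms of Fourier transform}, J. Fourier Anal. Appl. \textbf{12} (2006), 213--223.

\bibitem{Stolyarov} D.~Stolyarov, \emph{Dimension estimates for vectorial measures with restricted spectrum}, arXiv:2010.14961.

\bibitem{Tolsa} X.~Tolsa, \emph{Rectifiability of measures and the $\beta_p$ coefficients}, Publ. Mat. \textbf{63} (2019); arXiv:1708.02304.
\end{thebibliography}

\end{document}
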